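\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{problem}{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\overline{\Gamma}}
\newcommand{\Rub}{R_{\mathrm{ub}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\abs}[1]{\lvert#1\rvert}
\DeclareMathOperator{\dist}{dist}

\title{A uniformly bounded homotopy from $\gamma$ to $1$ for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Kasparov's $\gamma$-element of any Gromov hyperbolic group can be joined to the trivial representation by a homotopy of Fredholm modules in which all the group elements act with norm bounded by one constant. For an infinite group with property (T) no unitary homotopy exists, and Lafforgue's homotopy allows the norms to grow exponentially. The result carries out, for all hyperbolic groups, the approach to the Baum--Connes conjecture proposed by Julg.
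\end{abstract}

\maketitle

\section{Introduction}

The homotopy classes of unitary Fredholm modules over a group $\Gamma$ form Kasparov's representation ring $R(\Gamma)=KK^\Gamma(\CC,\CC)$. For many groups it contains a distinguished idempotent $\gamma$, and the equality $\gamma=1$ implies the Baum--Connes conjecture with coefficients \cite{Kas}. This equality fails for infinite groups with property (T), because their trivial representation cannot be deformed through unitary representations.

Julg \cite{Ju} observed that for the application to the Baum--Connes conjecture it is enough to deform through \emph{uniformly bounded} representations on Hilbert spaces. Such homotopies define a group $\Rub(\Gamma)$, and one is led to the following problem, whose history is told in \cite{GJV}.

\begin{problem}
Is $\gamma=1$ in $\Rub(\Gamma)$ for the groups of rank one with property (T), such as cocompact lattices in $Sp(n,1)$ and, more generally, hyperbolic groups?
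\end{problem}

Homotopies from $\gamma$ to $1$ have been constructed
\begin{itemize}
\item through unitary representations, for groups acting properly on trees \cite{JV}, and for all groups with the Haagerup property \cite{HK},
\item through representations on Banach spaces, for a class containing the hyperbolic groups \cite{L02,MY},
\item through representations on Hilbert spaces satisfying $\norm{\pi(g)}\le C_se^{s\abs g}$, where $s>0$ is arbitrary, for hyperbolic groups \cite{L12}.
\end{itemize}
The last result, due to Lafforgue, is the closest to ours, and it already implies the Baum--Connes conjecture with coefficients. For $Sp(n,1)$ there are uniformly bounded representations approaching the trivial one, and uniformly bounded representations with proper cocycles \cite{Cow,Ni,Ve}, but there too the homotopy has been pursued with slow exponential growth \cite{JN}. In higher rank, strong property (T) obstructs the whole approach \cite{L08}.

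In this paper we answer the question positively for every hyperbolic group (Theorem~\ref{thm:main}). In other words, one can take $s=0$ in Lafforgue's theorem. We are not aware of any infinite group with property (T) for which the answer was known.

The outline of the homotopy is Lafforgue's: we contract the Rips complex towards a base-point, and conjugate by the exponential of a smoothed distance. The Hilbert norms are different. We start from a variant of Mineyev's flow \cite{Mi}, and treat its hitting probabilities as splines, in the spirit of \cite{AH}. They are H\"older continuous at infinity, and by Cannon's finiteness of cone types \cite{Can} there are only finitely many of them up to translation. The norm of a cochain measures how far it is, on each shadow, from a finite-dimensional space built out of the splines. Finite dimensionality makes this norm Hilbertian, while the H\"older property makes it almost independent of the base-point. The main difficulty is that the finite-dimensional space should also be closed under the contraction and under multiplication. We achieve this up to an error of arbitrarily high order, much as iterated integrals are truncated in the theory of rough paths \cite{Ly}. In degree zero the representations are modelled on those of Pytlik and Szwarc \cite{PS}.

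\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects the facts about shadows and Fredholm modules that we need. In Section~\ref{sec:geom} we construct the splines, the smoothed distance and the contraction. Section~\ref{sec:atoms} contains the approximation argument and the resulting atomic decomposition of cochains. The representations are defined and estimated in Section~\ref{sec:reps}, and Section~\ref{sec:homotopy} assembles them into the homotopy.

\section{Preliminaries}
\label{sec:prelim}

We first fix the notation and record some properties of shadows; for background on hyperbolic groups see \cite{BH}. Then we define $\Rub(\Gamma)$ and prove three general lemmas about Fredholm modules.

\subsection{Conventions}

Throughout, $\Gamma$ is a hyperbolic group with a word metric $d$, length $\abs x=d(1,x)$, Gromov product $(x,y)_o$, and Gromov compactification $\cG$. We fix an integer $\delta\ge1$ such that
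\[
(x,z)_o\ge\min\{(x,y)_o,(y,z)_o\}-\delta
\]
for all $o,x,y,z$, and put $L=8\delta$. We also fix $h>0$ such that balls of radius $n$ have at most $e^{hn}$ elements. The group acts on functions by $(gf)(y)=f(g^{-1}y)$. The symbol $\norm f$ denotes the supremum norm of a function, and ``almost all'' means ``all but finitely many''. We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on the objects fixed so far.

\subsection{Shadows and types}

For an integer $r\ge0$ define the \emph{shadow}
\[
U_r(o,x)=\{y:(o,y)_x\le r\}=\{y:(x,y)_o\ge d(o,x)-r\},
\]
and let $U_r(x)=U_r(1,x)$. The $k$-neighborhood of $U_r(o,x)$ is contained in $U_{r+k}(o,x)$.

\begin{lemma}\label{lem:shadows}
Shadows have the following properties.
\begin{enumerate}[(a)]
\item If $x'$ lies on a geodesic from $o$ to $x$, then $U_r(o,x)\subseteq U_r(x',x)$. If also $d(x',x)\ge r$, then $U_r(o,x)\subseteq U_\delta(o,x')$.
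\item If $o'\notin U_{r+\delta}(o,x)$, then $U_r(o,x)\subseteq U_{r+\delta}(o',x)$.
\item If $x'\in U_r(o,x)$, then $U_{r'}(o,x')\subseteq U_{r+r'}(o,x)$.
\item The set $\{x:(o,y)_x\le r\}$ meets every sphere in a number of points bounded in terms of $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first part of (a) and part (c) follow from the triangle inequality. The second part of (a) is the hyperbolicity inequality for $x',x,y$ based at $o$, and (b) is that for $o,o',y$ based at $x$. The set in (d) lies within bounded distance of a geodesic from $o$ to $y$.
\end{proof}

The \emph{$r$-type} of $x$ consists of the residue of $\abs x$ modulo $L$ and the function $y\mapsto\min\{(1,xy)_x,r+1\}$. It determines the \emph{shape} $x^{-1}U_r(x)$, and the function $y\mapsto\abs{xy}-\abs x$ on it. The next lemma is a form of Cannon's theorem \cite{Can}.

\begin{lemma}\label{lem:types}
There are finitely many $r$-types. If $x'\in U_r(x)$, then the $r'$-type of $x'$ is determined by $x^{-1}x'$ and the $(r+r'+1)$-type of $x$.
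\end{lemma}

\begin{proof}
For large $R$ put $q(y)=\frac12\max_{\abs b\le R}(\abs x+\abs y-\abs{xb}-d(b,y))$. Only finitely many functions $q$ arise as $x$ varies. We have $q(y)\le(1,xy)_x$, with equality if a geodesic from $1$ to $xy$ meets $B(x,R)$, and in particular if $(1,xy)_x\le r+1+\delta$. Otherwise, taking $xb$ on a geodesic from $x$ to $1$ with $\abs b=r+1+\delta$, we get $q(y)\ge r+1$. Hence $q$ determines the function in the definition of the $r$-type. The second claim follows from $U_{r'+1}(x')\subseteq U_{r+r'+1}(x)$.
\end{proof}

\subsection{Uniformly bounded cycles}

Let $B$ be $\CC$ or the algebra of continuous functions on a compact interval. A \emph{uniformly bounded cycle} over $B$ is a triple $(\cE,\pi,F)$, where $\cE$ is a countably generated $\mathbb Z/2$-graded Hilbert $B$-module, $\pi$ is a representation of $\Gamma$ by even adjointable operators with $\sup_g\norm{\pi(g)}<\infty$, and $F$ is an odd adjointable operator such that $F^2-1$ and all $[F,\pi(g)]$ are compact. Cycles over an interval are called \emph{homotopies}, and $\Rub(\Gamma)$ is the group of homotopy classes of cycles over $\CC$.

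Passing to an equivalent inner product, or perturbing $F$ by a compact operator, does not change the class of a cycle. A \emph{degenerate} cycle, for which $F^2=1$ and $[F,\pi(g)]=0$, represents $0$. Using only unitary $\pi$ gives $R(\Gamma)$; as usual, polar decomposition shows that it is immaterial whether $F$ is required to be self-adjoint. The next lemma is a version of one used in \cite{L12}.

\begin{lemma}\label{lem:exact}
Let $\pi$ be a uniformly bounded representation on a graded Hilbert space. Suppose that $D,J,K$ are bounded odd operators such that $D$ commutes with $\pi$, $D^2=0$ and $DJ+JD=1$, while $DK+KD-1$, $K^2$ and all $[K,\pi(g)]$ are compact. Then the cycle with $F=D+K$ represents $0$.
\end{lemma}

\begin{proof}
The operator $k=DK+KD-1$ commutes with $D$. Replace $K$ by $K-Jk$, and then by $KDK$. After these compact perturbations, $DK+KD=1$ and $K^2=0$. Now $e=DK$ is an idempotent onto the invariant subspace $\ker D$, and $e\pi(g)(1-e)$ is compact. Therefore
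\[
\pi^s(g)=\pi(g)-s\,e\pi(g)(1-e),\qquad 0\le s\le1,
\]
are representations forming a homotopy. The operator $D$ is a $\pi^1$-equivariant isomorphism from $\ker e$ onto the range of $e$, with inverse $K$, so the last cycle is degenerate.
\end{proof}

The action of $\Gamma$ on $\cG$ is amenable \cite[Section 5.3]{BO}: for every finite $\Phi\subseteq\Gamma$ and $\eta>0$ there are nonnegative $a_g\in C(\cG)$, almost all zero, with $\sum_ga_g=1$ and $\sum_g\abs{ka_g-a_{kg}}<\eta$ for $k\in\Phi$. This makes it possible to average contractions modulo compact operators.

\begin{lemma}\label{lem:average}
Let $\mathcal Q$ be the graded algebra of adjointable operators on $\cE$ modulo compact ones. Let $(u_g)$ be a bounded even representation of $\Gamma$ in $\mathcal Q$, and $\varphi\colon C(\cG)\to\mathcal Q$ an even unital $*$-homomorphism with $u_g\varphi(a)u_g^{-1}=\varphi(ga)$. Suppose that $D,J\in\mathcal Q$ are odd and commute with $\varphi$, that $D$ commutes with all $u_g$, and that $D^2=0$ and $DJ+JD=1$. Then there is an odd $K\in\mathcal Q$, commuting with $\varphi$ and all $u_g$, such that $DK+KD=1$ and $K^2=0$.
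\end{lemma}

\begin{proof}
If finitely many $T_g$ commute with $\varphi$, then by factoring the sum as a row, a diagonal matrix and a column we get
\[
\Big\lVert\sum\varphi(b_g)T_g\Big\rVert\le\Big\lVert\sum\abs{b_g}\Big\rVert\max\norm{T_g}.
\]
Hence the elements $J'=\sum_g\varphi(a_g)u_gJu_g^{-1}$ are bounded independently of $\Phi$ and $\eta$, and $\norm{u_kJ'u_k^{-1}-J'}\lesssim\eta$ for $k\in\Phi$. They are odd, commute with $\varphi$, and satisfy $DJ'+J'D=1$. The corona of a $\sigma$-unital $C^*$-algebra is countably degree-one saturated \cite{FH}. In particular, a countable system of equations of degree one has a solution, provided that its finite subsystems have arbitrarily good approximate solutions in a fixed ball. So there is an element $K'$ with the listed properties which commutes with all $u_g$. Since $K'^2$ commutes with $D$, we may take $K=K'DK'$.
\end{proof}

\subsection{The $\gamma$-element}

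By \cite{KS}, there are a proper $\Gamma$-algebra $A$ and elements $\eta\in KK^\Gamma(\CC,A)$ and $\theta\in KK^\Gamma(A,\CC)$ whose product $\gamma=\eta\otimes_A\theta$ becomes $1$ over every proper $\Gamma$-space. By Tu's theorem \cite{Tu} (see also \cite{MN}), if $\Gamma$ acts amenably on a compact metrizable space $Y$, then $1_{C(Y)}\otimes\gamma=1$ in $KK^\Gamma(C(Y),C(Y))$.

\begin{lemma}\label{lem:gamma}
Suppose that $\xi\in R(\Gamma)$ is the restriction of an element of $KK^\Gamma(C(Y),\CC)$, with $Y$ as above, and that $\xi=1$ in $\Rub(\Gamma)$. Then $\xi=\gamma$.
\end{lemma}

\begin{proof}
The first assumption gives $\gamma\xi=\xi$. Let $Z$ be a proper $\Gamma$-space over which $A$ is fibered, and $c$ a cutoff function on $Z$, so that $\sum_gc(gz)=1$. For a uniformly bounded cycle $(\cE,\pi,F)$ over $B$ put
\[
\Theta(z)=\sum_gc(gz)\pi(g)^*\pi(g).
\]
This function is continuous, bounded above and below, and $\pi(g)^*\Theta(gz)\pi(g)=\Theta(z)$. It therefore defines an equivalent $\Gamma$-equivariant inner product on $A\otimes\cE$, and so an element of $KK^\Gamma(A,A\otimes B)$. We obtain a map $\Rub(\Gamma)\to KK^\Gamma(A,A)$, which on unitary cycles is tensoring with $1_A$. Thus $1_A\otimes\xi=1_A$, and $\gamma\xi=\eta\otimes_A(1_A\otimes\xi)\otimes_A\theta=\gamma$.
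\end{proof}

\section{The geometric constructions}
\label{sec:geom}

In this section we introduce a class of functions whose restrictions to shadows have finitely many degrees of freedom. Within this class we then construct a partition of unity, a smoothed distance, and a contraction of the Rips complex.

\subsection{Functions of finite type}

For $f\colon\Gamma\to\CC^q$ put $Z^r_xf=x^{-1}(\one_{U_r(x)}f)$. A $\Gamma$-invariant linear space $\cS$ of such functions has \emph{finite type} if for every $r$ there is a finite-dimensional space which, for each $f\in\cS$, contains $Z_x^rf$ for almost all $x$. It suffices to test this on generators of the $\Gamma$-module $\cS$, since there are finitely many shapes, and by Lemma~\ref{lem:shadows}(b), for fixed $g$,
\begin{equation}\label{eq:translate}
U_r(x)\subseteq U_{r+\delta}(g,x)\quad\text{for almost all }x.
\end{equation}
A function has finite type if the module generated by it does.

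We will often use the following \emph{choice of representatives}. Suppose that we are given a family of pairs $(f,\Omega)$, with $f\in\cS$ and finitely many distinct sets $\Omega$, such that the functions $\one_\Omega f$ span a finite-dimensional space. Then there is a finite-dimensional $V\subseteq\cS$ such that each $f$ agrees on its $\Omega$ with some $v\in V$. If the functions in $\cS$ are bounded, we may take $\norm v\lesssim\sup_\Omega\abs f$.

Finite type is clearly preserved by sums, pointwise products and right translations. By Lemma~\ref{lem:types}, any function of the $r$-type has finite type. Moreover, a scalar function $f$ has finite type if and only if, for every $r$, the kernel $f(a^{-1}b)$ agrees with a kernel of finite rank on the set $\{(a,b):(a,b)_1\le r\}$. This condition is symmetric, so it passes to the function $y\mapsto f(y^{-1})$.

\begin{lemma}\label{lem:sum}
Let $\psi_1,\dots,\psi_q$ have finite type, and fix $r_0$. Consider the functions $c\colon\Gamma\to\CC^q$ such that $y\psi_i$ is supported in $U_{r_0}(y)$ whenever $c_i(y)\ne0$, and put $\Sigma c=\sum_{i,y}c_i(y)\,y\psi_i$. For every $r$ there is a finite-dimensional space $V$, spanned by translates of the $\psi_i$, such that
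\[
\Sigma c-\Sigma(\one_{U_{r+\delta}(x)}c)
\]
agrees on $U_r(x)$ with an element of $xV$, for all $c$ and $x$. In particular, if $Z^{r+\delta}_xc$ ranges over a finite-dimensional space, then so does $Z^r_x\Sigma c$.
\end{lemma}

\begin{proof}
The sum is finite at each point. If $y\notin U_{r+\delta}(x)$, then $U_r(x)\subseteq U_{r+\delta}(y,x)$, and on the latter set $y\psi_i$ agrees with an element of $xV$, for a suitable fixed $V$. For the last claim, note that $x^{-1}\Sigma(\one_{U_{r+\delta}(x)}c)$ is a fixed linear function of $Z_x^{r+\delta}c$.
\end{proof}

\subsection{Splines}

Let $S_n$ be the sphere of radius $nL$ centered at $1$. Consider the Markov chain which from a point $y$ with $(n+1)L\le\abs y<(n+2)L$, where $n\ge0$, jumps to a uniformly chosen element of
\[
N(y)=\{x\in S_n:(x,y)_1\ge nL-\delta\}.
\]
These sets are nonempty, and $N(y)\subseteq B(y,3L)$. For $n\ge0$ let $p_n(y)$ be the law of the first position of length less than $(n+1)L$ of the chain started at $y$, and let $p_{-1}(y)$ be the unit mass at $1$. For $x\in S_n$ we define the \emph{spline}
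\[
s_x(y)=p_n(y)(x).
\]

\begin{lemma}\label{lem:splines}
There is $\epsilon>0$ such that the following hold.
\begin{enumerate}[(a)]
\item If $p_n(y)(x)\ne0$, then $y\in U_{2\delta}(x)$.
\item $\norm{p_n(y)-p_n(y')}_{\ell^1}\lesssim e^{-\epsilon((y,y')_1-nL)}$.
\item The function $x^{-1}s_x$ is determined by the $4L$-type of $x$, and has finite type.
\end{enumerate}
\end{lemma}

\begin{proof}
If $(x',y)_1\ge\abs{x'}-2\delta$ and $x\in N(x')$, then $(x',y)_1\ge\abs x$, and so $(x,y)_1\ge\abs x-2\delta$. This gives (a) by induction.

Suppose that $k\ge1$ and $(y,y')_1\ge(k+1)L$. Any points $x$ and $x'$ in the supports of $p_k(y)$ and $p_k(y')$ lie in $S_k$, and by (a) they satisfy $(x,x')_1\ge kL-4\delta$. The point of $S_{k-1}$ on a geodesic from $1$ to $x$ therefore belongs to both $N(x)$ and $N(x')$. As these sets have bounded cardinality, passing from $k$ to $k-1$ shrinks $\norm{p_k(y)-p_k(y')}_{\ell^1}$ by a definite factor. This proves (b).

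A trajectory ending at $x$ stays in $U_{2\delta}(x)$, and for $y$ in this set $N(y)\subseteq U_{4L}(x)$. The first claim of (c) follows. In particular, there are finitely many functions $x^{-1}s_x$. Now fix $x$ and $r$. For long $z$ choose $k$ with $(k+1)L\le\abs z-r<(k+2)L$. By the Markov property, on $U_r(z)$ we have $s_x=\sum_{x'\in S_k}s_x(x')s_{x'}$. Only the points $x'$ with $(x',z)_1\ge kL-3\delta$ contribute, and they lie within bounded distance of $z$. Hence $s_x$ has finite type.
\end{proof}

\subsection{A smoothed distance}

We need a substitute of finite type for the metric of Mineyev and Yu \cite{MY}. Put
\[
\kappa(a,b)=\sum_{u,v}s_u(a)s_v(b),\qquad\rho(a,b)=\sum_{x\in\Gamma}\kappa(x^{-1}a,x^{-1}b),
\]
where the first sum runs over $u,v\in S_1$ with $(u,v)_1\le2\delta$. If $s_u(a)\neq0$, then $(u,a)_1\ge6\delta$. So by hyperbolicity $\kappa(a,b)=0$ unless $(a,b)_1\le4\delta$, and $\kappa(a,b)=1$ if $(a,b)_1=0$ and $\abs a,\abs b\ge2L$. Thus $\rho$ is finite, symmetric and invariant, $\rho(a,a)=0$, and $\rho\ge d-4L$. We write
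\[
\rho(y)=\rho(1,y),\qquad\beta_g(y)=\rho(1,y)-\rho(g,y).
\]

\begin{lemma}\label{lem:rho}
After decreasing $\epsilon$, the following hold.
\begin{enumerate}[(a)]
\item $\abs{\rho(a,b)-\rho(a,b')}\le\lambda d(b,b')$ for some constant $\lambda$.
\item If $d(a,a')=d(b,b')=1$, then
\[
\abs{\rho(a,b)-\rho(a',b)-\rho(a,b')+\rho(a',b')}\lesssim e^{-\epsilon d(a,b)}.
\]
\item If $(a,b)_z\le r$, then $\abs{\rho(a,b)-\rho(a,z)-\rho(z,b)}\le C_r$.
\item The function $y\mapsto\rho(y)$ has finite type.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the points $x$ near a geodesic from $a$ to $b$ contribute to $\rho(a,b)$. By Lemma~\ref{lem:splines}(b), for adjacent $b,b'$ the contribution of $x$ to the difference in (a) is $O(e^{-\epsilon d(x,b)})$, and its contribution to the one in (b) is $O(e^{-\epsilon d(a,x)-\epsilon d(x,b)})$. Summing over $x$ proves both. Part (c) follows by summing (b) along geodesics from $z$ to $a$ and to $b$, whose $i$-th and $j$-th points are at distance at least $i+j-2r$. Finally, $\rho(\cdot)=\sum_{u,x}s_u(x^{-1})\,x\psi_u$, where $\psi_u$ is the sum of the $s_v$ with $v\in S_1$ and $(u,v)_1\le2\delta$. So (d) follows from Lemma~\ref{lem:sum} with $r_0=4\delta$.
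\end{proof}

\subsection{Contracting the Rips complex}

Let $\Delta$ be the finite-dimensional complex whose simplices are the subsets of $\Gamma$ of diameter at most $3L$. Its $p$-chains form a subspace of $\Lambda^{p+1}\CC\Gamma$. We regard an alternating $p$-cochain as a vector-valued function of its first vertex; supports, restrictions and finite type are understood accordingly. The coboundary is denoted by $D$. A function $b$ on $\Gamma$ acts on cochains by multiplication by $\bar b$, where $\bar b(\sigma)$ is the mean of $b$ over the vertices of $\sigma$.

A cochain of positive degree is \emph{tame} if it decays exponentially, and a cochain $f$ of degree $0$ is tame if $Df$ is. In the second case $f$ is bounded, and its oscillation on $U_r(x)$ is exponentially small in $\abs x$. Indeed, the $k$-th point of a geodesic from $x$ to a point of $U_r(x)$ has length at least $\abs x+k-2r$.

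For $n\ge-1$ let $H_n(y_0\wedge\dots\wedge y_p)$ be the antisymmetrization in $y_0,\dots,y_p$ of the prism
\[
\sum_{i=0}^p(-1)^ip_n(y_0)\wedge\dots\wedge p_n(y_i)\wedge p_{n+1}(y_i)\wedge\dots\wedge p_{n+1}(y_p).
\]
It vanishes for large $n$, and $H_n$ is a chain homotopy between the exterior powers of $p_n$ and $p_{n+1}$.

Let us check that $H_n$ preserves the chains of $\Delta$. This is clear for $n=-1$. For $n\ge0$, let $y,y'$ satisfy $d(y,y')\le3L$, let $x$ be in the support of $p_n(y)+p_{n+1}(y)$, and $x'$ in that of $p_n(y')+p_{n+1}(y')$. We need $d(x,x')\le3L$, and may assume that $x\ne y$. Then $nL\le\abs x\le\abs y-L$. It follows that $\big\lvert\abs x-\abs{x'}\big\rvert\le2L$, because $\abs{x'}<(n+2)L$, and either $\abs{x'}\ge nL$ or $x'=y'$. By Lemma~\ref{lem:splines}(a),
\[
(x,x')_1\ge\min\{\abs x-2\delta,(y,y')_1,\abs{x'}-2\delta\}-2\delta,
\]
and so $d(x,x')\le\max\{2L+8\delta,\,d(y,y')-L+4\delta\}\le3L$.

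Let $J$ be the transpose of $\sum_nH_n$, extended by zero in degree $0$, and put $J_o=oJo^{-1}$ for $o\in\Gamma$. We have
\begin{equation}\label{eq:contraction}
DJ+JD=1\ \text{in positive degrees},\qquad JDf=f-f(1)\ \text{in degree }0.
\end{equation}
We write $Jf=\sum_\sigma f(\sigma)j_\sigma$, where $j_\sigma$ is the image of the cochain dual to the simplex $\sigma$.

\begin{lemma}\label{lem:J}
There is $r_0$ such that the following hold.
\begin{enumerate}[(a)]
\item If $x$ is a vertex of $\sigma$, then $j_\sigma$ is supported in $U_{r_0}(x)$. The cochain $x^{-1}j_\sigma$ is bounded, has finite type, and is determined by $x^{-1}\sigma$ and the $r_0$-type of $x$.
\item If $f$ is tame, then $Jf$ is tame and $\sup_o\norm{J_of}<\infty$.
\item For every $r$ and every finite-dimensional space $V$ of cochains there is a finite-dimensional space $V^+$, spanned by cochains $J_ov$ with $v\in V$ and by translates of the $j_\sigma$, with the following property. If $f$ agrees on $U_{r+\delta}(x)$ with an element of $xV$, then $Jf$ agrees on $U_r(x)$ with an element of $xV^+$.
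\end{enumerate}
\end{lemma}

\begin{proof}
A nonzero term of the prism has $p_n(y_i)\ne p_{n+1}(y_i)$, so every simplex occurring in it has a vertex in $S_{\max\{n,0\}}$. Hence only the indices with $nL=\abs x+O(1)$ contribute to $j_\sigma$. Its value at $(y_0,\dots,y_p)$ is a polynomial in the numbers $p_n(y_i)(x')$ with $x'\in\sigma$, each of which is $s_{x'}(y_i)$, $\one_{\{x'\}}(y_i)$ or a constant. Now (a) follows from Lemmas~\ref{lem:types} and~\ref{lem:splines}.

If $p\ge1$, then replacing all $y_i$ by $y_0$ annihilates the prism. By Lemma~\ref{lem:splines}(b), for $\tau$ of positive dimension we thus have $\abs{j_\sigma(\tau)}\lesssim e^{-\epsilon d(\sigma,\tau)}$. Only the simplices $\sigma$ near a geodesic from $1$ to $\tau$ contribute to $Jf(\tau)$, so $J$ preserves tameness when $\deg f\ge2$. When $\deg f=1$, use $DJf=f-JDf$. The bound on $J_of$ follows from Lemma~\ref{lem:shadows}(d).

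By (a), $Jf=\Sigma c$ as in Lemma~\ref{lem:sum}, where each $c_i$ is a component of $f$ times a function of the $r_0$-type. By that lemma, in (c) we may assume that $f=xv$ with $v\in V$. Then $Z_x^{r+\delta}c$ lies in a fixed finite-dimensional space, and hence so does $Z^r_xJf$, which is a restriction of $J_{x^{-1}}v$. It remains to choose representatives.
\end{proof}

\section{Approximation and atoms}
\label{sec:atoms}

The aim of this section is Proposition~\ref{prop:atoms}, which decomposes every cochain into atoms supported in shadows. The atoms must stay under control when we apply $D$ or $J$, or multiply by $e^{t\bar\beta_g}$. Each multiplication enlarges the relevant space of finite type, but we will see that the successive enlargements are smaller and smaller.

\subsection{An almost stable space}

Let $\cB$ be the $\Gamma$-module generated by the constants, the splines, and the functions $\beta_g$. By Lemmas~\ref{lem:splines} and~\ref{lem:rho} it has finite type and consists of tame functions, and every $b\in\cB$ has oscillation $O(e^{-\epsilon\abs x})$ on $U_r(x)$.

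We call a graded $\Gamma$-invariant space of tame cochains \emph{admissible} if it has finite type and contains the constant functions and the finitely supported cochains. It is \emph{stable} if it is also preserved by $D$ and $J$, and hence by all $J_o$. If $\cS$ is admissible, then so is the span $\cB\cS$ of the products $\bar bf$, and by Lemma~\ref{lem:J} so is $\cS+\sum_oJ_o\cS$. Starting from $\cS+D\cS$ and applying the last operation $\dim\Delta$ times, we get an admissible space $\widehat\cS$. It is preserved by $J$ for reasons of degree, and by $D$ because of~\eqref{eq:contraction}.

Let $\dist_U$ be the distance in the supremum seminorm over $U$. For admissible spaces $\cS\subseteq\cS'$ we write $\cS'\prec_\alpha\cS$ if for every $r$ there is a finite-dimensional $V\subseteq\cS$ such that each $f\in\cS'$ satisfies
\[
\dist_{U_r(x)}(f,xV)=O(e^{-\alpha\abs x}).
\]
By~\eqref{eq:translate}, this too can be tested on generators.

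\begin{lemma}\label{lem:prec}
Suppose that $\cS'\prec_\alpha\cS$.
\begin{enumerate}[(a)]
\item If $\cS$ is stable, then $\widehat{\cS'}\prec_\alpha\cS$.
\item $\cB\cS'\prec_{\alpha+\epsilon}\cB\cS+\cS'$.
\item If $\cS''\prec_\alpha\cS'$, then $\cS''\prec_{\alpha/2}\cS$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $r$. Since $\cS'$ has finite type, there are finite-dimensional $V\subseteq\cS$ and $V'\subseteq\cS'$ such that for $f\in\cS'$ and almost all $x$
\[
f=xv+xw\quad\text{on }U_{r+\delta}(x),
\]
with $v\in V$, $w\in V'$ and $\norm w=O(e^{-\alpha\abs x})$.

In (a), adjoining $D\cS'$ clearly preserves the relation, so it is enough to approximate $Jf$. By Lemma~\ref{lem:J}, $\norm{J(xw)}\lesssim\norm w$, and $J(f-xw)$ agrees on $U_r(x)$ with an element of $xV^+$, where $V^+\subseteq\cS$.

For (b), take $b\in\cB$ and write on $U_r(x)$
\[
\bar bf=\bar b\cdot xv+b(x)\,xw+(\bar b-b(x))\,xw.
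\]
For almost all $x$, the sum of the first two terms agrees on $U_r(x)$ with the $x$-translate of an element of a fixed finite-dimensional subspace of $\cB\cS+\cS'$. The last term is $O(e^{-(\alpha+\epsilon)\abs x})$.

For (c), let $f\in\cS''$, and let $x'$ be a middle vertex of a geodesic from $1$ to a long element $x$. On $U_\delta(x')\supseteq U_r(x)$ we have $f=x'v'+O(e^{-\alpha\abs x/2})$, with $v'$ in a fixed finite-dimensional subspace of $\cS'$. As $f$ is bounded, we may take $v'$ bounded. Now approximate $x'v'$ on $U_r(x',x)\supseteq U_r(x)$ using $\cS'\prec_\alpha\cS$.
\end{proof}

Let $\cS_0$ be a stable space containing $\cB$, and put $\cS_{k+1}=\widehat{\cB\cS_k}$.

\begin{proposition}\label{prop:stable}
For any $\alpha$ and $m\ge1$ there is $k$ such that $\cS_{k+m}\prec_\alpha\cS_k$.
\end{proposition}

\begin{proof}
Tame cochains are bounded, so $\cS_1\prec_0\cS_0$. If $\cS_{k+1}\prec_{k\epsilon}\cS_k$, then parts (b) and (a) of Lemma~\ref{lem:prec} give $\cS_{k+2}\prec_{(k+1)\epsilon}\cS_{k+1}$. By induction and part (c), $\cS_{k+m}\prec_{k\epsilon/2^m}\cS_k$ for all $k$.
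\end{proof}

We now fix the parameters for the rest of the paper:
\[
T=h+1,\qquad\alpha=h+2+\lambda T,\qquad r_1=2\delta+3L,\qquad r_2=r_1+3\delta,
\]
an integer $m\ge\alpha/\epsilon$, and $k$ as in Proposition~\ref{prop:stable}. Let $V\subseteq\cS_k$ be a graded finite-dimensional space, containing the constants, which witnesses $\cS_{k+m}\prec_\alpha\cS_k$ for $r=r_1+\delta$. Then the norm
\[
\norm f_*=\norm f+\sup_xe^{\alpha\abs x}\dist_{U_{r_1+\delta}(x)}(f,xV)
\]
is finite on $\cS_{k+m}$.

\begin{lemma}\label{lem:taylor}
Let $b\in\cB$ be real and $w\in\cS_{k+1}$, both ranging over finite-dimensional spaces, with $\norm b\le M$. For $\phi\in C^m[-M,M]$ we have
\[
\norm{\phi(\bar b)w}_*\lesssim\norm\phi_{C^m}\norm w.
\]
\end{lemma}

\begin{proof}
On $U_{r_1+\delta}(x)$, Taylor's formula gives
\[
\phi(\bar b)w=\sum_{j<m}\frac{\phi^{(j)}(b(x))}{j!}(\bar b-b(x))^jw+O\big(e^{-m\epsilon\abs x}\norm\phi_{C^m}\norm w\big).
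\]
The cochains $(\bar b-b(x))^jw$ lie in a fixed finite-dimensional subspace of $\cS_{k+m}$, on which $\norm\cdot_*\lesssim\norm\cdot$.
\end{proof}

\subsection{The atomic decomposition}

For each shape $\Omega=x^{-1}U_{r_1}(x)$ choose a graded linear map $\Pi_\Omega$ from cochains to $V$, depending only on the values at finitely many points of $\Omega$, such that $\Pi_\Omega v=v$ on $\Omega$ for $v\in V$. Put $\Pi_x=x\Pi_\Omega x^{-1}$. Then
\begin{equation}\label{eq:Pi}
\sup_{U_{r_1}(x)}\abs{\Pi_xf-f}\lesssim\dist_{U_{r_1}(x)}(f,xV).
\end{equation}
Below, $f(1)$ stands for the constant function equal to the value at $1$ of the degree $0$ part of $f$.

\begin{proposition}\label{prop:atoms}
There are $R$, a graded finite-dimensional space $W\subseteq\cS_{k+1}$ containing the constants, and graded linear maps $a_x$, $x\in\Gamma$, vanishing on constants, such that every cochain satisfies
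\[
f=f(1)+\sum_xa_x(f),
\]
and the following hold.
\begin{enumerate}[(a)]
\item $a_x(f)$ belongs to the space $W_x$ of elements of $xW$ supported in $U_{r_1}(x)$.
\item $\norm{a_x(f)}\lesssim\sup_{B(x,R)}\abs f$.
\item If $z\notin U_{r_2}(x)$ and $f=zf'$ on $U_{r_2}(x)$, then $\norm{a_x(f)}\lesssim e^{-\alpha d(z,x)}\norm{f'}_*$.
\item If $f$ is supported in $U_r(z)$, then $\norm{a_x(f)}\le C_re^{-\alpha d(z,x)}\norm{z^{-1}f}_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $x\in S_n$ put
\begin{equation}\label{eq:atom}
a_x(f)=\sum_{x'\in S_{n+1}}s_x(x')\,\bar s_{x'}(\Pi_{x'}f-f)-\bar s_x(\Pi_xf-f),
\end{equation}
and let $a_x=0$ off the spheres $S_n$. Since $\sum_{x\in S_n}s_x(x')=1$ for $x'\in S_{n+1}$, the sum of these terms over $S_n$ is $E_{n+1}f-E_nf$, where
\[
E_nf=f+\sum_{x\in S_n}\bar s_x(\Pi_xf-f).
\]
On each simplex $E_nf$ is eventually equal to $f$. After adding $E_0f-f(1)$ to $a_1(f)$, we get the required expansion. The resulting maps vanish on constants by~\eqref{eq:Pi}.

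The points $x'$ in~\eqref{eq:atom} lie in $U_{2\delta}(x)$, within bounded distance of $x$. By the Markov property, the function $s_x-\sum_{x'}s_x(x')s_{x'}$ is nonnegative and supported within bounded distance of $x$. Similarly, $1-s_1$ has finite support. So $a_x(f)$ is supported in $U_{r_1}(x)$, and it is a combination of $\bar s_x\Pi_xf$, the cochains $\bar s_{x'}\Pi_{x'}f$, the product of $f$ with a bounded function supported near $x$, and, if $x=1$, the constant $f(1)$. This gives (a) and (b).

In (c) we have $x\ne1$. If $y$ is $x$ or one of the points $x'$, then $U_{r_1+\delta}(y)\subseteq U_{r_2}(x)$ does not contain $z$. Hence $U_{r_1}(y)\subseteq U_{r_1+\delta}(z,y)$, and the estimate follows from~\eqref{eq:Pi} and~\eqref{eq:atom}.

By (c), in (d) we may assume that $z\in U_{r_2}(x)$. If $a_x(f)\ne0$, then $x\in U_{r+R}(z)$, so $d(z,x)=(1,z)_x+(1,x)_z\le r_2+r+R$, and (b) applies.
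\end{proof}

\section{The representations}
\label{sec:reps}

For $0\le t\le T$, the formula
\[
\pi_t(g)f=e^{t\bar\beta_g}\,gf
\]
defines a representation of $\Gamma$ on cochains. In this section we realize these representations as a norm continuous family on Hilbert spaces, and prove that they are bounded uniformly in both $g$ and $t$.

\subsection{The Hilbert spaces}

Fix a graded inner product on $W$, transport it to the spaces $W_x$, and let $\cK$ be their Hilbert direct sum. Put
\[
A_tf=\big(e^{-t\rho(x)}a_x(f)\big)_x,\qquad\Lambda_t\big((w_x)_x\big)=\sum_xe^{t\rho(x)}w_x.
\]
The second sum is finite on each simplex, and $\Lambda_tA_tf=f-f(1)$. We say that a family $(M_t)_{0\le t\le T}$ of matrices on $\cK$ is \emph{local} if its entries $M_t(y,x)$ and their derivatives in $t$ are $O(e^{-(h+1)d(x,y)})$. By the Schur test, it is then a norm continuous family of bounded operators. The algebra $C(\cG)$ acts diagonally on $\cK$, and commutes with local families modulo compact operators.

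\begin{lemma}\label{lem:local}
The families $Q_t=A_t\Lambda_t$, $D_t=A_tD\Lambda_t$ and $J^t=A_tJ\Lambda_t$ are local.
\end{lemma}

\begin{proof}
If $w\in W_x$, then $w$, $Dw$ and $Jw$ are supported in $U_r(x)$ for a fixed $r$. Their translates by $x^{-1}$ lie in a fixed finite-dimensional subspace of $\cS_{k+1}$, and have norm $O(\norm w)$. For $J$ this holds because, by Lemmas~\ref{lem:types} and~\ref{lem:J}(a), $x^{-1}Jw$ is determined by $x^{-1}w$ and the $(r_0+r_1+1)$-type of $x$. It remains to use Proposition~\ref{prop:atoms}(d) and Lemma~\ref{lem:rho}(a).
\end{proof}

The operators $Q_t$ are idempotent. We put
\[
\cH'_t=Q_t\cK,\qquad\cH_t=\CC\oplus\cH_t',
\]
with $\CC$ in degree $0$. The map $A_t$ identifies $\cH'_t$ with the space of cochains $f$, modulo constants, such that $A_tf\in\cK$. By~\eqref{eq:contraction}, on this space
\begin{equation}\label{eq:exact}
D_t^2=0,\qquad D_tJ^t+J^tD_t=1.
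\end{equation}
We extend both operators by zero on $\CC$. For $t>0$ we identify $\cH_t$ with the space of all cochains such that $A_tf\in\cK$, by means of
\begin{equation}\label{eq:identify}
f\mapsto\big(\sqrt t\,f(1),A_tf\big).
\end{equation}
For $t=0$ we let $\pi_0$ act trivially on $\CC$, and by translations on $\cH'_0$.

\begin{lemma}\label{lem:continuous}
For each $g$, the operators $\pi_t(g)$ are bounded on $\cH_t$, and $\pi_t(g)(1\oplus Q_t)$ is norm continuous on $[0,T]$. Modulo compact operators, $\pi_t(g)$ commutes with $D_t$, and conjugates the compression of $a\in C(\cG)$ to that of $ga$.
\end{lemma}

\begin{proof}
Here the constants may depend on $g$. If $w\in W_x$, then $gw$ is supported in $U_r(gx)$ with $r=r_1+\abs g$. On $U_{r+3L}(gx)$ we have $\beta_g=\beta_g(gx)+(gx)b$, where $b$ is a real function from a fixed finite-dimensional subspace of $\cB$, and $\norm b\lesssim e^{-\epsilon\abs x}$. By Lemma~\ref{lem:taylor} and Proposition~\ref{prop:atoms}(d), the entries of $A_t\pi_t(g)\Lambda_t$ and their derivatives in $t$ are $O(e^{-(h+1)d(gx,y)})$. This proves the continuity of the block acting on $\cK$, and its covariance with $C(\cG)$.

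Applying Lemma~\ref{lem:taylor} to $b/\norm b$ and $\phi(s)=e^{t\norm bs}-1$, we also see that this block differs from $A_tg\Lambda_t\cdot\operatorname{diag}(e^{t\beta_g(gx)})$ by a compact operator. The first factor commutes with $D_t$, and the second is given by an element of $C(\cG)$. So the commutator with $D_t$ is compact.

The remaining blocks of $\pi_t(g)$ have rank at most one. They are the scalar $e^{-t\rho(g)}$, the functional $\xi\mapsto\sqrt te^{-t\rho(g)}(\Lambda_t\xi)(g^{-1})$, which involves finitely many coordinates, and the vector $\sqrt t\,A_t\big((e^{t\beta_g}-1)/t\big)$. All three are continuous, the last one again by Lemma~\ref{lem:taylor} and Proposition~\ref{prop:atoms}(d), and as $t\to0$ they tend to $1$, $0$ and $0$.
\end{proof}

\subsection{Uniform boundedness}

The following estimate is the heart of the proof.

\begin{proposition}\label{prop:bounded}
We have $\sup\{\norm{\pi_t(g)}:g\in\Gamma,\ 0\le t\le T\}<\infty$.
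\end{proposition}

\begin{proof}
By continuity we may assume that $t>0$. The constants below depend neither on $g$ nor on $t$. Let $\epsilon'>0$ be a common rate of decay for the elements of $W$ of positive degree and the coboundaries of those of degree $0$.

Take a homogeneous $w\in W_x$ with $\norm w=1$, and put
\[
u=gx,\qquad f=e^{t\rho(x)}\pi_t(g)w.
\]
For $y\in\Gamma$, let $z$ be the point of length $\lfloor(u,y)_1\rfloor$ on a geodesic from $1$ to $u$. By hyperbolicity, $(1,y)_z$ and $(u,y)_z$ are at most $\delta+1$. Suppose that $a_y(f)\ne0$. Since $f$ is supported in $U_{r_1}(g,u)$, we have $(g,y)_u\le r_1+R$, and so
\[
d(g,y)\ge d(g,u)+d(u,z)+d(z,y)-O(1).
\]
Thus, for a fixed $r_3$,
\begin{equation}\label{eq:behind}
(g,z)_u\le r_3,\qquad(o,y)_z\le r_3\quad\text{for }o\in\{1,u,g\}.
\end{equation}
We claim that
\begin{equation}\label{eq:key}
e^{-t\rho(y)}\norm{a_y(f)}\lesssim\big(e^{-\epsilon'd(u,z)}+t\big)e^{-td(u,z)}e^{-(h+1)d(z,y)}.
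\end{equation}

Let $r=r_2+r_3+R+\delta$, and let $U$ be the intersection of the shadows $U_r(o,z)$ over $o\in\{1,u,g\}$. The set $z^{-1}U$ takes finitely many values. Since $W$ consists of tame cochains of finite type, by choosing representatives we get
\[
gw=c+zw'\quad\text{on }U,
\]
where $c$ is a bounded constant, equal to $0$ in positive degrees, and $w'$ lies in a fixed finite-dimensional subspace of $\cS_{k+1}$, with $\norm{w'}\lesssim e^{-\epsilon'd(u,z)}$. Likewise, by parts (c) and (d) of Lemma~\ref{lem:rho}, on the $3L$-neighborhood of $U$ we have $\beta_g=\beta_g(z)+zb$, where $b$ is a bounded real element of a fixed finite-dimensional subspace of $\cB$. Therefore, up to an additive constant, $f$ agrees on $U$ with $zf'$, where
\[
f'=e^{t\rho(g,u)+t\beta_g(z)}\big(e^{t\bar b}w'+c(e^{tb}-1)\big).
\]
By~\eqref{eq:behind} and Lemma~\ref{lem:rho}(c), $\rho(g,u)+\beta_g(z)\le\rho(z)-d(u,z)+O(1)$. So Lemma~\ref{lem:taylor} yields
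\begin{equation}\label{eq:fprime}
\norm{f'}_*\lesssim e^{t\rho(z)}\big(e^{-\epsilon'd(u,z)}+t\big)e^{-td(u,z)}.
\end{equation}

For $o\in\{z,u,g\}$, hyperbolicity and~\eqref{eq:behind} give $(1,o)_y\ge d(z,y)-r_3-\delta$. Hence, if $d(z,y)>r_2+r_3+2\delta$, then none of these points lies in $U_{r_2+\delta}(y)$, and $U_{r_2}(y)\subseteq U$ by parts (b) and (c) of Lemma~\ref{lem:shadows}. In this case Proposition~\ref{prop:atoms}(c) gives
\[
\norm{a_y(f)}\lesssim e^{-\alpha d(z,y)}\norm{f'}_*.
\]
For smaller $d(z,y)$ the same follows from Proposition~\ref{prop:atoms}(b), because $B(y,R)\subseteq U$. Together with~\eqref{eq:fprime} and Lemma~\ref{lem:rho}(a), this proves~\eqref{eq:key}.

Now define
\[
k(z,u)=e^{-\epsilon'd(u,z)}+te^{-td(u,z)}\quad\text{if }(1,u)_z=0\text{ and }(g,z)_u\le r_3,
\]
and $k(z,u)=0$ otherwise. By Lemma~\ref{lem:shadows}(d), the first condition leaves boundedly many points $z$ at each distance from $u$, and the second leaves boundedly many points $u$ at each distance from $z$. So all row and column sums of $k$ are at most a constant times
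\[
\sum_{n\ge0}\big(e^{-\epsilon'n}+te^{-tn}\big)\lesssim1.
\]
By~\eqref{eq:key}, the $(y,x)$ entry of $A_t\pi_t(g)\Lambda_t$ is dominated by $\sum_ze^{-(h+1)d(y,z)}k(z,gx)$. The Schur test, applied to each of the two kernels, shows that this operator is uniformly bounded.

It remains to treat the summand $\CC$, whose unit vector is the constant function $t^{-1/2}$. Repeating the above argument with $x=1$ and $w=1$, we may take $w'=0$, which removes the term $e^{-\epsilon'd(u,z)}$ from~\eqref{eq:key}. Hence
\[
\norm{A_t\pi_t(g)t^{-1/2}}_\cK^2\lesssim t^{-1}\sum_{n\ge0}t^2e^{-2tn}\lesssim1.
\]
Finally, let $f\in\cH_t$ be a unit vector of degree $0$, and put $y=g^{-1}$. Then
\[
\sqrt t\,\abs{(\pi_t(g)f)(1)}=\sqrt te^{-t\rho(y)}\abs{f(y)}\lesssim1+\sqrt t\sum_{x:\,(1,y)_x\le r_1}e^{-td(x,y)}e^{-t\rho(x)}\norm{a_x(f)},
\]
and this is bounded by the Cauchy--Schwarz inequality and Lemma~\ref{lem:shadows}(d).
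\end{proof}

\subsection{The unitary end}

Let $\ell^2(\Delta)$ be the space of square summable cochains, on which $\Gamma$ acts unitarily by translations.

\begin{lemma}\label{lem:end}
The map $\Psi f=e^{-T\bar\rho}f$ is an isomorphism from $\cH_T$ onto $\ell^2(\Delta)$, intertwining $\pi_T$ with the translations. Up to operators of rank one, the matrix entries of $\Psi$ and $\Psi^{-1}$ between a point $x$ and a simplex $\sigma$ are $O(e^{-(h+1)d(x,\sigma)})$.
\end{lemma}

\begin{proof}
The intertwining property is immediate from the definition of $\beta_g$. If $w\in W_x$, then on the support of $w$ we have $\bar\rho(\sigma)-\rho(x)\ge d(x,\sigma)-O(1)$, which gives the bound for the entries of $\Psi\Lambda_T$. The image of the constant function is square summable, since $T>h$. In the other direction, by Proposition~\ref{prop:atoms}(b) the matrix of $A_Te^{T\bar\rho}$ has bounded entries, vanishing when $d(x,\sigma)>R$.
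\end{proof}

\section{The homotopy}
\label{sec:homotopy}

We now combine the representations of Section~\ref{sec:reps} with the lemmas of Section~\ref{sec:prelim}.

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
For every hyperbolic group $\Gamma$ we have $\gamma=1$ in $\Rub(\Gamma)$.
\end{theorem}

\begin{proof}
Let $\cE$ be the range of the idempotent $(1\oplus Q_t)$ in the Hilbert module $C([0,T],\CC\oplus\cK)$, graded by the parity of the degree. By Lemmas~\ref{lem:local} and~\ref{lem:continuous}, the families $D_t$, $J^t$ and $\pi_t(g)$ define adjointable operators on $\cE$, and by Proposition~\ref{prop:bounded} the representation is uniformly bounded. Norm continuous families of compact operators are compact on $\cE$.

Let $C(\cG)$ act on $\CC$ by evaluation at $1$. The orthogonal projection onto $\cE$ belongs to the $C^*$-algebra generated by the idempotent, so it commutes with $C(\cG)$ modulo compact operators. Compression therefore defines a unital $*$-homomorphism $\varphi$ from $C(\cG)$ to the operators on $\cE$ modulo compact ones. By~\eqref{eq:exact} and Lemma~\ref{lem:continuous}, the assumptions of Lemma~\ref{lem:average} are satisfied. Lift the resulting element to an odd operator $(K_t)$ on $\cE$, and put $F_t=D_t+K_t$. Modulo compact operators, $F^2=1$ and $F$ commutes with $\Gamma$ and $\varphi$. We have obtained a homotopy of uniformly bounded cycles $(\cH_t,\pi_t,F_t)$.

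At $t=0$, up to a perturbation of finite rank, the cycle is the direct sum of the trivial representation in degree $0$ and a cycle on $\cH'_0$. On $\cH_0'$ the operator $D_0$ commutes with $\pi_0$, so by~\eqref{eq:exact} and Lemma~\ref{lem:exact} the second summand represents $0$. Hence our cycles represent $1$ in $\Rub(\Gamma)$.

At $t=T$, Lemma~\ref{lem:end} turns the cycle into a unitary one on $\ell^2(\Delta)$, with operator $\Psi F_T\Psi^{-1}$. Let $\xi\in R(\Gamma)$ be its class. The action of $\Gamma$ on the space $Y$ of probability measures on $\cG$ is amenable, as one sees by integrating the functions $a_g$. Sending a simplex to the uniform measure on its vertices, we get a covariant representation of $C(Y)$ on $\ell^2(\Delta)$. By Lemma~\ref{lem:end}, modulo compact operators $\Psi^{-1}$ conjugates $a\in C(Y)$ to $\varphi(a|_{\cG})$. So the operator of the cycle commutes with $C(Y)$ modulo compact operators, and $\xi$ comes from $KK^\Gamma(C(Y),\CC)$. By Lemma~\ref{lem:gamma}, $\xi=\gamma$.
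\end{proof}

\subsection{Examples}

Theorem~\ref{thm:main} applies to the cocompact lattices in $Sp(n,1)$ with $n\ge2$ and in $F_4^{-20}$. These groups are infinite and have property (T), so $1-\gamma$ is a nonzero element of the kernel of the natural map $R(\Gamma)\to\Rub(\Gamma)$. The same holds for every infinite hyperbolic group with property (T).

The $\gamma$-element restricts to the $\gamma$-element of any subgroup, so the conclusion of the theorem passes to all subgroups of hyperbolic groups. The theorem does not cover the Lie groups $Sp(n,1)$ and $F_4^{-20}$ themselves.

\end{document}
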